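# A Direct Proof of the PCP Theorem, and the Hardness of Constraint Satisfaction Problems on Expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** A 2-CSP over an alphabet of size $q$ can be approximated to small additive error when its constraint graph is a $\lambda$-spectral expander and $q$ is at most a small power of $1/\lambda$ (Barak, Raghavendra and Steurer). Alev, Jeronimo and Tulsiani extended this to $k$-CSPs on high-dimensional expanders.

We show that a polynomial relation between alphabet and expansion is necessary. For every $\lambda\le 1/2$, it is NP-hard to approximate 2-CSPs within an absolute constant on $\lambda$-expanders whose degree and alphabet size are $\mathrm{poly}(1/\lambda)$. The earlier reductions known to us need alphabets of size $\exp(\mathrm{poly}(1/\lambda))$. We also prove hardness on partite high-dimensional expanders, including two-dimensional ones of bounded degree.

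These results come from a new, short proof of the PCP theorem that uses neither proof composition nor gap amplification. The prover encodes an assignment as a linear combination of block Hankel determinants over a fixed prime field. These functions have logarithmic degree, but they are affine along the edges of a high-dimensional expander. As a result, the query complexity and the soundness stay constant while the field, and with it the expansion, grows.

## 1 Introduction

We study how well constraint satisfaction problems (CSPs) can be approximated on expanding instances. Following work of Arora et al. [AKK+08] on Unique Games, Barak, Raghavendra and Steurer [BRS11] solved 2-CSPs over an alphabet of size $q$ up to additive error $\varepsilon$ whenever the constraint graph has second singular value $\lambda\le(\varepsilon/q)^{O(1)}$. Alev, Jeronimo and Tulsiani [AJT19] proved the analogue for $k$-CSPs on high-dimensional expanders (HDXs), under the condition $\lambda\le\varepsilon^{O(1)}(kq)^{-O(k)}$. They noted that such algorithms limit the PCPs one can hope to build on these objects [DK17].

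For fixed $k$ and $\varepsilon$, both results apply as long as the alphabet size is a small power of $1/\lambda$. This paper addresses the converse:

> *How large must the alphabet be before expanding instances become hard?*

The standard ways of making a PCP expand, such as powering [Din07] and fortification [Mos14], give each new vertex the labels of $\mathrm{poly}(1/\lambda)$ old vertices. They produce alphabets of size $\exp(\mathrm{poly}(1/\lambda))$, and we know of no better NP-hardness result. We close this exponential gap.

**Connections to PCP constructions.** For a small alphabet on a good expander, one wants local views that are described by $O(1)$ field elements and yet contain many well-spread proof symbols. Reed–Muller codes of constant degree have such views, but their length is $2^{n^{\Omega(1)}}$. At polynomial length the degree grows. The views must then be shortened by composition, which confines queries to small clusters.

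We therefore construct a PCP that needs no composition. This is of independent interest. The original proof of the PCP theorem [AS98, ALM+98] composes twice, and Dinur's proof composes logarithmically many times. Amireddy et al. [ABS+25, ABS+26] brought the number down to one, and [ABS+25] names zero as the stronger goal.

**Our results.** All constants in the following statements are absolute.

**Theorem 1.1.** *There is an $\varepsilon_0>0$ such that, for every $\lambda\in(0,1/2]$, it is NP-hard to distinguish satisfiable 2-CSP instances from those of value at most $1-\varepsilon_0$, even when the constraint graph is a regular $\lambda$-expander and both its degree and the alphabet size are $(1/\lambda)^{O(1)}$. The reduction from 3SAT runs in time $n^{O(\log(1/\lambda))}$.*

**Theorem 1.2.** *There is an $\varepsilon_0>0$ such that, for every $\lambda\in(0,1/2]$, the same gap problem is NP-hard for $k$-CSPs whose constraint complex is a $k$-partite one-sided $\lambda$-HDX, in each of the following settings:*

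1. *$k\ge2$ is any fixed integer, and the alphabet has size $(1/\lambda)^{O(k)}$;*
2. *$k=3$, every vertex lies in $(1/\lambda)^{O(1)}$ constraints, and the alphabet size depends only on $\lambda$.*

Both theorems are derived from the following verifier. For fixed $p$, it gives the PCP theorem.

**Theorem 1.3.** *For every sufficiently large prime $p$, 3SAT has a verifier of the following form. On formulas of size $n$, the proof is a pair of functions $\mathbb F_p^{O(\log n)}\to\mathbb F_p$. The verifier picks a uniform point $x$, makes $O(\log p)$ bits of further random choices, and queries the proof at $O(1)$ affine images of $x$. It has perfect completeness, and it rejects unsatisfiable formulas with probability $\Omega(1)$, independently of $p$.*

**Remark 1.4.** The exponents in Theorem 1.1 are large, so it matches [BRS11] only up to a polynomial. The complexes in Theorem 1.2 are partite, so they are not two-sided expanders in the sense of the main theorem of [AJT19]. They do have bounded threshold rank, and so for small alphabets they are covered by the algorithm in Section 7 of that paper. For $k\ge3$ we do not obtain bounded degree and a polynomial alphabet at the same time.

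**Our techniques.** Proofs are functions on a space of cyclic sequences. Three small abelian groups act on this space, each by adding a shifted copy of one sequence to another. We use the code of all functions that have constant degree along the orbits of these groups. Expansion gives this code distance and local testability.

The main new observation is that the code contains a large family of block Hankel determinants. They are indexed by words, and a derivative followed by a shift removes the first letter of the word. This lets us express 3SAT by a *constant* number of difference equations between two codewords. A random point then suffices to check the equations.

**Other related work.** Our group action is an affine variant of the Kaufman–Oppenheim complexes [KO18]. Its spectral analysis follows Dymara–Januszkiewicz [DJ02] and Ershov–Jaikin-Zapirain [EJ10].

Our code is a variant of the codes of Dinur, Liu and Zhang [DLZ23]. They proved distance, local testability and the multiplication property, and they asked for a sum-check protocol for their codes. The local-to-global argument in Section 5 follows theirs and those of [KKL16, DEL+22, PK22]. We give a full proof because our action is not free and because we need constants independent of $p$.

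The recurrence in Section 6 is a form of sum-check [LFKN92]. Packing logarithmically many auxiliary functions into one linear form is an idea from [ABS+25].

Bafna, Minzer, Vyas and Yun [BMVY25] embedded PCPs in HDXs of polylogarithmic degree, over large alphabets. Good multiplicative locally testable codes were recently constructed in [Mul26]. Gay and Jeronimo [GJ26] obtained constant-query PCPs of length $O(n\log n)$ by a transformation from codes to PCPs. Those PCPs are far shorter than ours, and we claim no priority over that work for avoiding composition as such. What Theorem 1.1 needs, and what is new to our knowledge, is a polynomial-size PCP whose local degree is an absolute constant as the field grows.

## 2 Preliminaries and Notation

### 2.1 Linear Algebra

Finite sets carry the uniform measure $\mu$ and the corresponding inner product. We write $\mathrm{dist}$ for relative Hamming distance. The versions relative to a subset $O$ are $\mu_O$ and $\mathrm{dist}_O$. The projection onto constant functions is $\mathsf J$. We use the standard inequality $\|\mathsf P+\mathsf P'\|\le1+\|\mathsf P\mathsf P'\|$ for orthogonal projections.

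### 2.2 Expanders and CSPs

A regular multigraph with normalized adjacency operator $\mathsf A$ is a *$\lambda$-expander* if $\|\mathsf A-\mathsf J\|\le\lambda$.

A $k$-CSP instance is a distribution over constraints on $k$ variables. Its *value* is the largest probability with which a labeling satisfies a random constraint. Constraints on the same set of variables may be merged into their conjunction. This preserves satisfiability and does not increase the value.

The sets of constrained variables generate a weighted simplicial complex, the *constraint complex*. It is a *one-sided $\lambda$-HDX* if, for every face of size at most $k-2$, including the empty face, the graph of its link has second largest eigenvalue at most $\lambda$. For a $k$-partite complex, it suffices that in every such link the bipartite graph between any two colors has second singular value at most $\lambda$.

### 2.3 Polynomials

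Let $\mathbb F=\mathbb F_p$ with $p$ prime. Degree means total degree, and $\Delta_af(x)=f(x+a)-f(x)$. "Large $p$" means that $p$ exceeds a constant depending only on the degree parameter $d$. Constants in $O_d(\cdot)$ depend on nothing but $d$.

A nonzero polynomial of degree $d$ vanishes on at most a $d/p$ fraction of points. We also need the basic low-degree test, and only in at most $204$ variables.

**Fact 2.1** ([RS96]). *Let $p$ be a prime, large in terms of $d$ and $r$, and let $f:\mathbb F^r\to\mathbb F$. If $\delta=\Pr_{x,a}[\Delta_a^{d+1}f(x)\ne0]<1/(2(d+2)^2)$, then $f$ is within distance $2\delta$ of a polynomial of degree at most $d$.*

## 3 Proof Overview: Checking Disjointness

Suppose we want to verify that two tables satisfy $f_cg_c=0$ for all words $c$ of length $m=O(\log n)$. Suppose also that we have functions $H_c$ indexed by words, and operators $D_a$ computable with $O(1)$ queries, such that $D_aH_{ac}=H_c$ and $D_a$ annihilates every other $H$.

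Put $P(x,x')=\big(\sum_c f_cH_c(x)\big)\big(\sum_c g_cH_c(x')\big)$ and $\mathbf D_a=D_a\otimes D_a$. Applying these operators along a word $c$ of length $m$ gives $\mathbf D_cP=f_cg_c$. The functions
$$B_j(x,x',y)=\sum_{|c|=j}(\mathbf D_cP)(x,x')\,H_{\mathrm{rev}(c)}(y)$$
move the letters one at a time into the variable $y$. The tables are disjoint exactly when $B_m=0$. Each step obeys the same rule, $\mathbf D_aB_j=D^y_aB_{j+1}$, so all the steps can be packed into $O(1)$ equations for a single function.

The monomials $H_c=\prod_r x_{c_r}(2r)$ have the required algebraic behavior. However, over a fixed field they vanish almost everywhere, so an identity that holds at most points proves nothing.

We instead use Hankel determinants, of the form $\det[x_{c_r}(r+k)]_{r,k}$. The monomial above is the diagonal term, and differentiating in the corner entry still removes the first letter. The other terms restore the distance. In a block version of the matrix, adding a shifted copy of one sequence to another is a column operation everywhere except in one boundary column. The determinant is therefore affine along such moves, and these moves form an expander.

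## 4 Walks

Let $V$ be a finite-dimensional vector space over $\mathbb F$, and let $\mathcal L$ be a linear space of affine maps $V\to V$. Write $L^\circ$ for the linear part of $L$. A point of $\Omega=V^3$ has three *columns* $x_i$, indexed by $\mathbb Z_3$. Define bijections
$$s_i(L):\ x_i\leftarrow x_i+L(x_{i-1}),\qquad t_i(K):\ x_{i+1}\leftarrow x_{i+1}+K(x_{i-1}).$$
The group $U_i=\{s_i(L):L\in\mathcal L\}$ is isomorphic to $\mathcal L$. For affine $K$, the map $t_i(K)$ commutes with $U_i$ and $U_{i+1}$. Direct substitution gives
$$s_{i+1}(L')\,s_i(L)=s_i(L)\,s_{i+1}(L')\,t_i(L'^\circ L).\tag{1}$$

Whenever $i,j,k$ appear together as indices, they are the three elements of $\mathbb Z_3$. Let $G_k$ be the group generated by $U_i$ and $U_j$. Let $\mathsf P_k$ and $\mathsf Q_k$ be the orthogonal projections that average over $U_k$ and $G_k$, respectively. Put $\gamma=p^{-1/2}$.

**Theorem 4.1.** *We have*

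*(a) $\|\mathsf P_i\mathsf P_j-\mathsf Q_k\|\le\gamma$.*

*If $U_0,U_1,U_2$ generate a transitive group, then also*

*(b) $\sum_i\langle f,(\mathsf I-\mathsf P_i)f\rangle\ge(1-2\gamma)\|f-\mathsf Jf\|^2$ for all $f$;*

*(c) $\|\mathsf P_k\mathsf Q_k-\mathsf J\|\le\sqrt{2\gamma}$.*

### 4.1 Spectral Analysis: Proof of Theorem 4.1

(a) By taking adjoints, we may assume $j=i+1$. The maps $t_i(L'^\circ L)$ generate a central subgroup of $G_k$. Decompose the complex functions on $\Omega$ according to its characters $\chi$.

On the trivial component, $U_i$ and $U_j$ commute, so $\mathsf P_i\mathsf P_j=\mathsf Q_k$.

On any other component, $\mathsf Q_k=0$. Let the group act by its unitary permutation representation. Then (1) gives
$$\mathsf P_i\,s_j(L')\,\mathsf P_i=\chi\big(t_i(L'^\circ L)\big)\,\mathsf P_i\,s_j(L')\,\mathsf P_i\qquad\text{for all }L.$$
So this operator vanishes unless the scalar equals $1$ for every $L$. The maps $L'$ with that property form a proper subgroup of $\mathcal L$, which has index at least $p$. Averaging over $L'$ yields $\|\mathsf P_i\mathsf P_j\|^2=\|\mathsf P_i\mathsf P_j\mathsf P_i\|\le1/p$.

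(b) Let $\mathsf B_k=(\mathsf I-\mathsf P_i)+(\mathsf I-\mathsf P_j)$. It is zero on the image of $\mathsf Q_k$. By (a), it is at least $1-\gamma$ on the orthogonal complement. Hence $\mathsf B_k^2\succeq(1-\gamma)\mathsf B_k$.

For $\mathsf L=\sum_i(\mathsf I-\mathsf P_i)$ we have $\sum_k\mathsf B_k=2\mathsf L$ and $\sum_k\mathsf B_k^2=\mathsf L^2+\mathsf L$. Therefore $\mathsf L^2\succeq(1-2\gamma)\mathsf L$. By transitivity, the kernel of $\mathsf L$ consists of the constants, and (b) follows.

(c) If $f$ is $G_k$-invariant with mean zero, then (b) reads $\|f\|^2-\|\mathsf P_kf\|^2\ge(1-2\gamma)\|f\|^2$. ∎

### 4.2 The Space of Sequences

Fix a set $E$ of $67$ *rows* and an integer $m\ge1$. From now on $V=\mathbb F^{E\times\mathbb Z_{2m}}$. A point of $\Omega$ has coordinates $x_{e,i}(n)$, for $e\in E$, $i\in\mathbb Z_3$ and $n\in\mathbb Z_{2m}$.

Let $T$ be the shift $(Tv)_e(n)=v_e(n-1)$, and let $\delta_e\in V$ be the unit vector at $(e,0)$. Put $W=\mathbb F\times\mathbb F^E$. For $u=(u_*,(u_e)_e)\in W$, define
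$$L_u(v)=u_*Tv+\sum_eu_e\delta_e.$$
We take $\mathcal L=\{L_u\}$ and abbreviate $s_i(u)=s_i(L_u)$ and $t_i(w)=t_i(TL_w)$.

**Lemma 4.2.** *The groups $U_0,U_1,U_2$ generate a transitive group.*

*Proof.* The group contains translation by $\delta_e$ in each column. Suppose it contains translation by $v$ in column $i-1$. Taking the commutator with $s_i(1,0)$ shows that it contains translation by $Tv$ in column $i$. By induction, it contains translation by every $T^n\delta_e$ in every column. ∎

Make $N=W^3$ into a group by
$$(u,v,w)(u',v',w')=(u+u',\ v+v',\ w+w'+v_*u').$$
By (1), the map $\rho_i(u,v,w)=s_i(u)s_{i+1}(v)t_i(w)$ is a homomorphism from $N$ onto $G_{i-1}$.

Fix $x$, and parametrize its $G_{i-1}$-orbit by $\nu\mapsto\rho_i(\nu)x$. The $U_i$-orbits are then the images of the *flats of the first kind*, $\{(u,v,w):u\in W\}$. The $U_{i+1}$-orbits are the images of the *flats of the second kind*, $\{(u,v,w+v_*u):v\in W\}$.

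## 5 Local Testability

Let $\mathcal C_i(d)$ be the space of functions $f:\Omega\to\mathbb F$ such that $u\mapsto f(s_i(u)x)$ has degree at most $d$ for every $x$. Our code is $\mathcal C(d)=\bigcap_i\mathcal C_i(d)$. Clearly $\mathcal C(d_1)\cdot\mathcal C(d_2)\subseteq\mathcal C(d_1+d_2)$. The natural test rejects with probability
$$\mathrm{rej}_d(f)=\Pr_{i,u,x}\Big[\sum_{r=0}^{d+1}(-1)^r\tbinom{d+1}{r}f\big(s_i(ru)x\big)\ne0\Big].$$

We call the following bijections of $\Omega$ *elementary*:

- the maps $s_i(u)$;
- the partial shifts $\sigma_{E'}$, which apply $T$ to the rows in a set $E'\subseteq E$, in all three columns;
- the permutations of the rows.

**Theorem 5.1.** *For every $d$ there is a $d'$ such that the following hold for large $p$.*

1. *A nonzero $f\in\mathcal C(d)$ is nonzero on more than half of $\Omega$.*
2. *Every $f:\Omega\to\mathbb F$ satisfies $\mathrm{dist}(f,\mathcal C(d))=O_d(\mathrm{rej}_d(f))$.*
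3. *If $f\in\mathcal C(d)$ and $g$ is elementary, then $f\circ g\in\mathcal C(d')$.*

### 5.1 Testing on a Single Orbit

**Lemma 5.2.** *There are $d'$, $C_0$ and $\eta_0>0$, depending only on $d$, such that the following holds for large $p$. Let $f:N\to\mathbb F$ have degree at most $d$ on all flats of the first kind, and let $g:N\to\mathbb F$ have degree at most $d$ on all flats of the second kind. Suppose $\eta=\mathrm{dist}(f,g)\le\eta_0$. Then there is a polynomial $h$ of degree at most $d'$ that has degree at most $d$ on all flats of both kinds and lies within distance $C_0\eta\le1/20$ of both $f$ and $g$.*

*Proof.* Write points of $N$ as $(u,y)$ with $y\in W^2$. For $a\in W$, put
$$\epsilon_{u,a}(y)=\sum_{r=0}^{d+1}(-1)^r\tbinom{d+1}{r}\,g(u+ra,y).$$
The same expression for $f$ vanishes. Hence
$$\Pr_{u,a,y}[\epsilon_{u,a}(y)\ne0]\le(d+2)\eta.\tag{2}$$

*Differences in $y$.* Let $\tau_\xi$ denote translation by $\xi$ on functions of $y$. Let $Y_u$ be the subspace $\{(v,v_*u):v\in W\}$. By hypothesis, $g(u,\cdot)$ is annihilated by any product of $d+1$ operators $\tau_\xi-1$ with $\xi\in Y_u$.

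Fix $u$ and a direction $\zeta=(v,w)$. Put $a=w-v_*u$ and $\mathbf e=(1,0)\in W$. For $1\le r\le d+1$, let $\xi_r=r^{-1}(\mathbf e,\,u+ra)$. Then
$$\xi_r\in Y_{u+ra},\qquad \xi_r-\zeta=r^{-1}(\mathbf e,u)-(v,v_*u)\in Y_u.$$
The operator $\Pi=\prod_r(\tau_{\xi_r}-1)^{d+1}$ annihilates every term of $\epsilon_{u,a}$ with $r\ge1$. So $\Pi g(u,\cdot)=\Pi\epsilon_{u,a}$.

Regard $\Pi$ as an integer polynomial in $\theta=\tau_\zeta$ and $\nu_r=\tau_{\xi_r-\zeta}$. Then $(\theta-1)^{(d+1)^2}=\Pi+\iota$, where $\iota$ lies in the ideal generated by the $\nu_r-1$. Raise this identity to the power $d+1$. With $\kappa=(d+1)^3$, we get
$$(\theta-1)^\kappa=\Xi\,\Pi+\iota^{d+1},$$
where the polynomial $\Xi$ depends only on $d$. The operator $\iota^{d+1}$ annihilates $g(u,\cdot)$. Thus $\Delta_\zeta^\kappa g(u,\cdot)$ is a combination of $O_d(1)$ translates of $\epsilon_{u,a}$. When $(u,\zeta)$ is uniform, so is $(u,a)$. By (2),
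$$\Pr_{u,y,\zeta}\big[\Delta_{(0,\zeta)}^\kappa g(u,y)\ne0\big]=O_d(\eta).\tag{3}$$

*Differences in all directions.* Now let $(a,\zeta)$ be a uniform direction, and let $\alpha$ denote translation by $(a,0)$. In the binomial expansion of
$$(\alpha\theta-1)^{2\kappa}=\big(\alpha(\theta-1)+(\alpha-1)\big)^{2\kappa},$$
every term is divisible by $(\theta-1)^\kappa$ or by $(\alpha-1)^{d+1}$. By (2) and (3), $\Delta^{2\kappa}_{(a,\zeta)}g$ is nonzero at a random point with probability $O_d(\eta)$. Fact 2.1 gives a polynomial $h$ of degree at most $d'=2\kappa-1$ within distance $O_d(\eta)$ of $g$, and hence of $f$.

*Degree on flats.* For $\nu\in N$ and $a\in W$, consider
$$\sum_r(-1)^r\tbinom{d+1}{r}h\big((ra,0,0)\nu\big)\quad\text{and}\quad\sum_r(-1)^r\tbinom{d+1}{r}h\big((0,ra,0)\nu\big).$$
Both are polynomials of degree at most $2d'$ in $(a,\nu)$. Comparison with $f$ and with $g$, respectively, shows that both vanish with probability $1-O_d(\eta)$. For small $\eta_0$ and large $p$, they vanish identically.

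So the restriction of $h$ to any flat is annihilated by every $\Delta_a^{d+1}$. If that restriction had degree $\ell$ with $d<\ell\le d'<p$, then applying $\Delta_a^\ell$ would give $\ell!$ times its top homogeneous part at $a$. This is nonzero for some $a$, a contradiction. ∎

**Corollary 5.3.** *Let $O$ be a $G_k$-orbit. Call a function on $O$ a* local codeword *if it has degree at most $d$ along both $U_i$ and $U_j$.*

1. *A local codeword pulls back to a polynomial of degree at most $d'$ on $N$. In particular, distinct local codewords differ on at least $9/10$ of $O$.*
2. *If $f\in\mathcal C_i(d)$, $g\in\mathcal C_j(d)$ and $\eta=\mathrm{dist}_O(f,g)\le\eta_0$, then some local codeword is within distance $C_0\eta\le1/20$ of both on $O$.*

*Proof.* The parametrization $N\to O$ has fibers of equal size, so pulling back preserves distances. Part 1 is the case $\eta=0$ of Lemma 5.2.

For part 2, we check that the polynomial $h$ given by the lemma descends to $O$. Let $\nu_0$ stabilize the base point. Right multiplication by $\nu_0$ is an affine map of $N$ that preserves the pullback of $g$. Hence $h(\nu\nu_0)$ and $h(\nu)$ are polynomials of degree at most $d'$ at distance at most $1/10$. They are therefore equal. ∎

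### 5.2 From Local to Global: Proof of Theorem 5.1

**Distance.** Let $S$ be the support of $f$. Every $U_i$-orbit that meets $S$ has at least a $1-d/p$ fraction of its points in $S$. Theorem 4.1(b), applied to the indicator of $S$, gives
$$(1-2\gamma)\,\mu(S)(1-\mu(S))\le3\mu(S)\,d/p.$$
So $\mu(S)>1/2$ for large $p$.

**Testability.** Let $\varepsilon=\mathrm{rej}_d(f)$. We may assume that $\varepsilon$ is smaller than a suitable constant depending on $d$.

First apply Fact 2.1 on each $U_i$-orbit. If the rejection rate on the orbit is small, the nearby polynomial is unique, so it descends to the orbit as above. On the other orbits, use the zero function. This gives functions in $\mathcal C_i(d)$ within $O_d(\varepsilon)$ of $f$.

Next apply Corollary 5.3(2) on each $G_k$-orbit, again using zero where $\eta>\eta_0$. We obtain three functions
$$F_k\in\mathcal C_i(d)\cap\mathcal C_j(d),\qquad \mathrm{dist}(f,F_k)=O_d(\varepsilon).$$

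Let $R_k$ be the union of the $U_k$-orbits on which $F_i$ and $F_j$ are not identical. Both functions lie in $\mathcal C_k(d)$, so they differ on at least half of each such orbit. Thus the potential $\Phi=\sum_k\mu(R_k)$ is $O_d(\varepsilon)$.

Repeat the following step for as long as possible. Choose $k$ and a $G_k$-orbit $O$ such that $\mathrm{dist}_O(F_i,F_j)\le\eta_0$ and the local codeword $h$ from Corollary 5.3(2) is not $F_k|_O$. Replace $F_k|_O$ by $h$.

Before the step, $\mu_O(R_i)+\mu_O(R_j)\ge2(9/10-1/20)$. After it, this sum is at most $1/5$. Nothing else in $\Phi$ changes, so $\Phi$ drops by at least $\mu(O)$. The process therefore stops, and it changes the functions on a set of measure $O_d(\varepsilon)$.

When it stops, each $G_k$-orbit $O$ has either $\mathrm{dist}_O(F_i,F_j)>\eta_0$ or $F_k|_O=h$. Put $C_1=\max(2C_0,1/\eta_0)$. In both cases,
$$\mu_O(R_i),\ \mu_O(R_j)\ \le\ C_1\,\mathrm{dist}_O(F_i,F_j)\ \le\ C_1\,\mu_O(R_k).$$
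Let $r_k$ be the indicator of $R_k$, so that $\mathsf P_kr_k=r_k$. By Theorem 4.1(a) and (c),
$$\langle r_i,r_j\rangle\le\langle\mathsf Q_kr_i,\mathsf Q_kr_j\rangle+\gamma\Phi\le C_1^2\|\mathsf Q_k\mathsf P_kr_k\|^2+\gamma\Phi\le C_1^2(\Phi^2+2\gamma\Phi)+\gamma\Phi.$$

On the other hand, a point where $F_i\ne F_j$ lies in $R_k$ and also in $R_i$ or $R_j$. Hence $\mu(R_k)/2\le\langle r_k,r_i\rangle+\langle r_k,r_j\rangle$. Summing over $k$ gives
$$\Phi/2\le6C_1^2\Phi^2+(12C_1^2+6)\gamma\Phi.$$
For large $p$ and small $\varepsilon$, this forces $\Phi=0$. Then $F_0=F_1=F_2$ lies in $\mathcal C(d)$ and is within $O_d(\varepsilon)$ of $f$.

**Closure.** We must bound the degree of $v\mapsto f(g\,s_i(v)x)$. If $g\in U_i$ or $g$ is a row permutation, the degree is at most $d$. In the remaining cases,
$$s_{i-1}(u)s_i(v)=\rho_{i-1}(u,v,0),\qquad s_{i+1}(u)s_i(v)=\rho_i(v,u,u_*v),$$
$$\sigma_{E'}\,s_i(v)=\rho_{i-1}(0,\,v-v',\,v')\,\sigma_{E'},$$
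where $v'$ keeps only the coordinates $v_e$ with $e\in E'$. In each case the argument of $\rho$ is affine in $v$. Corollary 5.3(1) bounds the degree by $d'$. ∎

## 6 A PCP for 3SAT

**Theorem 6.1.** *Let $\varphi$ be a 3SAT formula of size $n$. For some $m=O(\log n)$ there are a set $\mathcal G$ of $O(1)$ maps, each a composition of $O(1)$ elementary maps and one of them the identity, and a system of $O(1)$ equations in two unknown functions $A,B:\Omega\to\mathbb F$, with the following properties. The equations at a point $x$ involve only the values $A(gx)$ and $B(gx)$ for $g\in\mathcal G$, and they can be written down in polynomial time. Moreover:*

1. *If $\varphi$ is satisfiable, the system has a solution in $\mathcal C(6)$.*
2. *For every $d$ there is an $\varepsilon_d>0$ such that the following holds for large $p$. If $\mathrm{rej}_d(A),\mathrm{rej}_d(B)\le\varepsilon_d$ and the equations fail on at most an $\varepsilon_d$ fraction of points, then $\varphi$ is satisfiable.*

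Theorem 1.3 follows at once. The verifier runs the degree-$6$ test on $A$ and $B$ and checks the equations at a random point.

### 6.1 Hankel Determinants

A *register* with alphabet $\Sigma$ is a set of rows identified with $\Sigma\times\mathbb Z_3$. For $a\in\Sigma$, let $X_a(n)$ be the $3\times3$ matrix $\big(x_{(a,h),i}(n)\big)_{h,i}$. For a word $c=c_0\cdots c_{\ell-1}$ with $\ell\le m$, define
$$H_c(x)=\det\big[X_{c_r}(r+k)\big]_{0\le r,k<\ell},\qquad H_\emptyset=1.$$
Since $r+k<2m$, position $0$ occurs only in the top-left block.

Let $\partial_a$ be the product of the unit differences in the three diagonal entries of $X_a(0)$. Let $\sigma$ be the partial shift of the register. For any function $f$ on $\Omega$, put
$$D_af=(\partial_af)\circ\sigma^2,\qquad D_c=D_{c_{\ell-1}}\cdots D_{c_0}.$$
A unit translation in a coordinate $x_{e,i}(0)$ belongs to $U_i$, so $D_a$ involves only elementary maps.

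**Lemma 6.2.** *Every $H_c$ lies in $\mathcal C(1)$. Moreover, $D_aH_c=H_{c'}$ if $c=ac'$, and $D_aH_c=0$ if $c$ does not begin with $a$.*

*Proof.* Index the columns of the matrix by pairs $(k,i)$. The map $s_i(u)$ changes only the columns of type $i$. For $k\ge1$, it adds $u_*$ times column $(k-1,i-1)$ to column $(k,i)$. These are column operations, and they do not affect the determinant. The remaining column $(0,i)$ changes by a linear function of $u$. So $H_c(s_i(u)x)$ is affine in $u$.

If $c$ does not begin with $a$, then $X_a(0)$ does not occur in the matrix, and $\partial_aH_c=0$. If $c=ac'$, then $X_a(0)$ occurs exactly once, as the top-left block. In that case $\partial_aH_c$ is the complementary minor
$$\det\big[X_{c'_r}(r+k+2)\big]_{0\le r,k<\ell-1}.$$
Composing with $\sigma^2$ turns this minor into $H_{c'}$. ∎

### 6.2 The Equations

We may assume that each ordered triple of variables carries at most one clause. To arrange this, replace each clause $\ell_1\vee\ell_2\vee\ell_3$ by $(\ell_1\vee\ell_2\vee w)\wedge(\bar w\vee\ell_3\vee\ell_3)$ with a fresh variable $w$.

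Name the variables by words in $\{0,1\}^m$, and let $\Sigma=\{0,1\}^3$. A word $c\in\Sigma^m$ is then a triple $(c^1,c^2,c^3)$ of names. For $b\in\{0,1\}^3$, let $\varphi_b$ be the set of words $c$ that carry the clause
$$(z_{c^1}=b_1)\vee(z_{c^2}=b_2)\vee(z_{c^3}=b_3).$$

Divide $E$ into five registers and one extra row $\#$. Registers $1,2,3$ have alphabet $\{0,1\}$, and registers $0,4$ have alphabet $\Sigma$. This uses $3(2+2+2+8+8)+1=67$ rows. A superscript in parentheses indicates the register. For $r=1,2,3$, let $\pi_r$ be the row permutation that exchanges registers $1$ and $r$. Define
$$K_b=\sum_{c\in\varphi_b}H_c^{(0)},\qquad H_{\rm all}=\sum_{v\in\{0,1\}^m}H^{(1)}_v,\qquad P_A=\sum_bK_b\prod_{r=1}^3(A-b_rH_{\rm all})\circ\pi_r.$$
The functions $K_b$ and $H_{\rm all}$ are sums of polynomially many determinants, so the verifier can evaluate them.

For $a=(a^1,a^2,a^3)\in\Sigma$, put $\mathbf D_a=D^{(0)}_aD^{(1)}_{a^1}D^{(2)}_{a^2}D^{(3)}_{a^3}$, and extend this notation to words as before. Let $\partial_\#$ be the unit difference in $x_{\#,0}(0)$, and let $Sf=f\circ\sigma_{\{\#\}}^2$. Operators that act on disjoint sets of rows commute, and $S^m$ is the identity.

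The system consists of the following equations.

- **(E1)** $A\circ g=A$, where $g$ is either the partial shift of all rows outside register 1, or the unit translation in a coordinate $x_{e,i}(0)$ with $e$ outside register 1.
- **(E2)** $\partial_\#B=P_A$.
- **(E3)** $\mathbf D_aB=D_a^{(4)}SB$ for each $a\in\Sigma$.

Let $\mathcal G$ be the set of maps that occur when these equations are expanded.

**Lemma 6.3.** *If $\varphi$ is satisfiable, then (E1)–(E3) have a solution in $\mathcal C(6)$. If they have any solution at all, then $\varphi$ is satisfiable.*

*Proof.* The maps in (E1) generate all translations outside register 1. So (E1) says exactly that $A$ depends only on register 1. For such an $A$, put $z_v=(D_v^{(1)}A)(0)$. The four factors in each term of $P_A$ depend on separate registers. By Lemma 6.2, for $|c|=m$,
$$(\mathbf D_cP_A)(0)=\begin{cases}\prod_r(z_{c^r}-b_r)&\text{if }c\in\varphi_b,\\[2pt] 0&\text{if }c\text{ carries no clause.}\end{cases}\tag{4}$$

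*Completeness.* Given a satisfying assignment $z$, let $A=\sum_vz_vH_v^{(1)}$. Then $\mathbf D_cP_A$ is constant for $|c|=m$, and by (4) it is zero. Put
$$B_j=\sum_{c\in\Sigma^j}(\mathbf D_cP_A)\,H^{(4)}_{\mathrm{rev}(c)}\quad(0\le j<m),\qquad B=\sum_{j=0}^{m-1}x_{\#,0}(2j)\,B_j.$$
The function $B$ is a linear combination of products of five Hankel determinants and one coordinate function. So $B\in\mathcal C(6)$. Equation (E2) holds because $B_0=P_A$.

Since $SB=\sum_jx_{\#,0}(2j)\,B_{(j+1)\bmod m}$, equation (E3) amounts to
$$\mathbf D_aB_j=D^{(4)}_aB_{(j+1)\bmod m}\qquad\text{for all }j.$$
For $j<m-1$, both sides equal $\sum_{|c|=j}(\mathbf D_{ca}P_A)H^{(4)}_{\mathrm{rev}(c)}$. For $j=m-1$, both sides are zero.

*Soundness.* Let $(A,B)$ be any solution, and let $|c|=m$. Applying (E3) $m$ times and commuting operators gives
$$\mathbf D_cB=D^{(4)}_{\mathrm{rev}(c)}S^mB=D^{(4)}_{\mathrm{rev}(c)}B.$$
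Now apply $\partial_\#$. By (E2), we get $\mathbf D_cP_A=D^{(4)}_{\mathrm{rev}(c)}P_A$. The right side is zero, because $P_A$ does not depend on register 4.

By (4), every clause has a position $r$ with $z_{c^r}=b_r$. Replacing the non-Boolean values of $z$ by arbitrary bits gives a satisfying assignment. ∎

### 6.3 Checking at a Random Point: Proof of Theorem 6.1

Part 1 is contained in Lemma 6.3.

For part 2, Theorem 5.1(2) gives $A',B'\in\mathcal C(d)$ within $O_d(\varepsilon_d)$ of $A,B$. The maps in $\mathcal G$ are bijections, so $(A',B')$ satisfies the equations outside a set of measure $O_d(\varepsilon_d)$. Choose $\varepsilon_d$ to make this measure less than $1/2$.

Substitute $(A',B')$ into one of the equations. The difference between the two sides is a polynomial of degree at most $4$ in functions $f\circ g$, where $f\in\{A',B',K_b,H_{\rm all}\}$ and $g\in\mathcal G$. By Theorem 5.1(3), this difference lies in $\mathcal C(d^*)$ for some $d^*$ depending only on $d$. By Theorem 5.1(1) for $d^*$, it is identically zero. So $(A',B')$ is an exact solution, and Lemma 6.3 shows that $\varphi$ is satisfiable. ∎

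## 7 Hardness on Expanders: Proof of Theorem 1.1

Each vertex will hold the restriction of the proof to all three-step walks that start at it. Because the degree is constant, this restriction is described by $O(1)$ field elements.

Let $\Lambda=\mathbb Z_3\times W^3$. An element $\omega=(i,u,v,w)$ of $\Lambda$ acts on $\Omega$ as $s_i(u)s_{i+1}(v)s_{i+2}(w)$.

Let $f\in\mathcal C(6)$ and $g\in\mathcal G$, and fix $x$ and $i$. By Theorem 5.1(3), the function $(u,v,w)\mapsto f(g\omega x)$ has bounded degree in each of $u,v,w$ when the other two are fixed. It is therefore a polynomial of degree at most an absolute constant $d$.

**The instance.** We first build a bipartite instance with a copy of $\Omega$ on each side. A label is a function $\alpha:\Lambda\times\mathcal G\to\mathbb F^2$ that, for each $i$ and $g$, is a pair of polynomials of degree at most $d$ in $(u,v,w)$. There are $p^{O(1)}$ labels.

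For each tuple $(y,g,\omega,\omega')\in\Omega\times\mathcal G\times\Lambda^2$, join the left vertex $\omega^{-1}y$ to the right vertex $\omega'^{-1}gy$. The constraint on their labels $(\alpha,\beta)$ requires that

- $\alpha(\omega,g)=\beta(\omega',\mathrm{id})$, and
- the values $\alpha(\omega,g')$ for $g'\in\mathcal G$, read as $(A,B)(g'y)$, satisfy the equations at $y$.

**Expansion.** The graph is regular of degree $|\mathcal G||\Lambda|^2=p^{O(1)}$. Its normalized biadjacency operator is $\mathsf A=\mathsf N\mathsf G\mathsf N^\dagger$. Here $\mathsf G$ is an average of permutation operators, and $\mathsf N$ is an average of products $\mathsf P_k\mathsf P_i\mathsf P_j$. Theorem 4.1 gives $\|\mathsf N-\mathsf J\|\le\gamma+\sqrt{2\gamma}$. Hence $\|\mathsf A-\mathsf J\|\le9/\sqrt p$.

**Completeness.** Given a solution $(A,B)$ in $\mathcal C(6)$, label the vertex $x$ on either side by $(\omega,g)\mapsto(A,B)(g\omega x)$. This satisfies every constraint.

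**Soundness.** Suppose that labelings $(\alpha_x)$ and $(\beta_x)$ violate an $\varepsilon$ fraction of the edges. Choose $\omega'_y\in\Lambda$ at random for each $y$, and set
$$(A,B)(y)=\beta_{(\omega'_y)^{-1}y}(\omega'_y,\mathrm{id}).$$
Call $(y,\omega)$ *bad* if the edge $(y,g,\omega,\omega'_{gy})$ is violated for some $g$. The expected fraction of bad pairs is at most $|\mathcal G|\varepsilon$. Fix a choice that achieves this bound.

If $(y,\omega)$ is not bad, then $\alpha_{\omega^{-1}y}(\omega,g)=(A,B)(gy)$ for all $g$, so the equations hold at $y$. Thus they fail on at most a $|\mathcal G|\varepsilon$ fraction of points.

Next choose $x$, $\omega=(i,u,v,w)$ and $a\in W$ uniformly. For $0\le r\le d+1$, put $\omega_r=(i,u+ra,v,w)$. Then $\omega_rx=s_i(ra)\,\omega x$, and each pair $(\omega_rx,\omega_r)$ is uniform. If none of these pairs is bad, then
$$(A,B)\big(s_i(ra)\,\omega x\big)=\alpha_x(\omega_r,\mathrm{id})\qquad\text{for all }r,$$
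and the right side has degree at most $d$ in $r$. The point $\omega x$ is uniform and independent of $(i,a)$. Hence $\mathrm{rej}_d(A)$ and $\mathrm{rej}_d(B)$ are at most $(d+2)|\mathcal G|\varepsilon$.

By Theorem 6.1, $\varphi$ is satisfiable whenever $\varepsilon\le\varepsilon_0:=\varepsilon_d/((d+2)|\mathcal G|)$.

**Removing the bipartition.** Take the vertex set $\Omega\times\mathbb F$. For each ordered pair $t\ne t'$, place a copy of the bipartite instance from $\Omega\times\{t\}$ to $\Omega\times\{t'\}$. Completeness is preserved because the honest labels are the same on both sides. Soundness is preserved by averaging over $(t,t')$.

The adjacency operator is the tensor product of $(\mathsf A+\mathsf A^\dagger)/2$ with the normalized adjacency operator of the complete graph on $p$ vertices. So the graph is a $9/\sqrt p$-expander. Choose a large prime $p\ge81/\lambda^2$ with $p=O(1/\lambda^2)$. Since $|\Omega|=p^{O(\log n)}$, the theorem follows. ∎

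## 8 Hardness on High-Dimensional Expanders

### 8.1 Polynomial Alphabets: Proof of Theorem 1.2(1)

Start from the bipartite instance of Section 7. A vertex of color $r\in[k]$ is a tuple $(x_{rs})_{s\ne r}\in\Omega^{k-1}$, labeled by $k-1$ old labels. To sample a constraint, choose an independent edge $(x_{rs},x_{sr})$ for each pair $r<s$, and require all the corresponding old constraints to hold.

Completeness is clear. For soundness, fix the edges of all pairs other than $(1,2)$ so as to maximize the acceptance probability. The labels of colors $1$ and $2$ then give a labeling of the bipartite instance whose value is at least as large.

In any link, the vertices of two remaining colors $r,s$ are independent apart from the single edge $(x_{rs},x_{sr})$. The operator between these colors is therefore $\mathsf A$ or $\mathsf A^\dagger$, tensored with an averaging operator of rank one. Its second singular value is at most $\lambda$. ∎

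The same bound holds between any two disjoint sets of colors. So the swap graphs of [AJT19] have only $O_k(1)$ eigenvalues above $\lambda$.

### 8.2 Bounded Degree: Proof of Theorem 1.2(2)

The partial shifts need not be short products of the maps $s_i(u)$. We pass to a larger action in which they are.

Apply the construction of Section 4 with $V'=\Omega$. A point of $\Omega'=\Omega^3$ then has three *blocks*. Let $\mathcal L'$ be spanned by

- the linear parts of the elementary maps, and their inverses;
- the translation parts of the elementary maps, viewed as constant maps;
- the three projections onto the columns of $\Omega$.

The dimension of $\mathcal L'$ is an absolute constant. Write $U_i'$ and $G'_k$ for the resulting groups. Call a product of $O(1)$ elements of $U'_0\cup U'_1\cup U'_2$ *short*.

**Lemma 8.1.** *For each elementary map $g$, some short product acts as $g$ on block $0$. Each $s_i(u)$, acting on any one block and fixing the other two, is short.*

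*Proof.* For $r\ne s$, let $e_{rs}(L)$ add $L(\text{block }s)$ to block $r$. The identity lies in $\mathcal L'$, so (1) shows that $e_{rs}(L)$ is short for every $L\in\mathcal L'$. This handles all translation parts.

For the linear part $g$ of an elementary map, we use Whitehead's identity. On blocks $0$ and $1$, the product $e_{01}(g)e_{10}(-g^{-1})e_{01}(g)$ sends $(x,x')$ to $(gx',-g^{-1}x)$. Precede it by the same product for $g=-I$. The result sends $(x,x')$ to $(gx,g^{-1}x')$.

Finally, the linear part of $s_i(u)$ on block $r$ is a commutator of two maps of the form $e_{sr}(L)$ and $e_{rs}(L')$. The first adds column $i-1$ of block $r$ to column $i-1$ of another block $s$. The second adds $u_*T$ times that column of block $s$ to column $i$ of block $r$. ∎

By Lemmas 4.2 and 8.1, the action on $\Omega'$ is transitive.

**The complex.** The vertices of color $k$ are the $G'_k$-orbits. Each point $\xi\in\Omega'$ contributes the triangle formed by the three orbits that contain it, with weight $1/|\Omega'|$. A vertex lies in at most $|G'_k|=p^{O(1)}$ triangles.

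A function of the color-$j$ vertex is invariant under $U'_i$ and $U'_k$. By Theorem 4.1(a), every vertex link therefore has second singular value at most $\gamma$. By Theorem 4.1(c), the graph between any two colors has second singular value at most $\sqrt{2\gamma}$. The same bound holds for the graph between one color and the opposite edges. So the complex is a one-sided $\lambda$-HDX for a suitable $p=O(\lambda^{-4})$.

**The constraints.** Using Lemma 8.1, lift the maps in $\mathcal G$ and the maps $s_i(u)$ to short products with the same action on block $0$. A function $\Omega'\to\mathbb F^2$ is subject to the following *checks* at $\xi$:

- the lifted equations of Theorem 6.1;
- the lifted degree-$6$ tests, for all $i$ and $u$;
- invariance under each $s_i(u)$ acting on block $1$, and under each $s_i(u)$ acting on block $2$.

Let $\ell=O(1)$ bound the lengths of all the products used. A label of a vertex is an $\mathbb F^2$-valued function on the points within word distance $\ell$ of its orbit. The number of labels is bounded in terms of $p$ alone. The constraint at $\xi$ requires that the three labels agree wherever their domains overlap, and that the color-$0$ label pass all checks at $\xi$.

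If $\varphi$ is satisfiable, the honest proof evaluated on block $0$ satisfies every constraint.

**Soundness.** Suppose a labeling violates an $\varepsilon$ fraction of the constraints. Let $\Psi(\xi)$ be the value assigned to $\xi$ by the label of its color-$0$ vertex.

Fix a product $g$ of length at most $\ell$, and follow it step by step from a uniform $\xi$. Each intermediate point is uniform, consecutive triangles share a vertex, and all their labels are defined at $g\xi$. So, except with probability $(\ell+1)\varepsilon$, the color-$0$ label at $\xi$ assigns the value $\Psi(g\xi)$ to $g\xi$. It follows that $\Psi$ fails each individual check on an $O(\varepsilon)$ fraction of points.

Fix blocks $0$ and $2$, apply Theorem 4.1(b) on block $1$ to the indicators of the level sets of $\Psi$, and sum. After averaging over the fixed blocks, this shows that resampling block $1$ changes $\Psi$ with probability $O(\varepsilon)$. The same holds for block $2$.

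Hence $\Psi$ is within $O(\varepsilon)$ of a function $(A,B)$ of block $0$ alone. Every query is uniformly distributed, so $(A,B)$ fails the equations and the degree tests with probability $O(\varepsilon)$. If $\varepsilon$ is below an absolute constant, Theorem 6.1 shows that $\varphi$ is satisfiable. ∎
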